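\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{claim}{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ur}{\mathbf{U}}
\newcommand{\s}{\mathbf{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sn}{sn}

\title[Ultrahomogeneous geodesic spaces]{Ultrahomogeneous geodesic spaces: Classification and oscillation stability.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the complete separable ultrahomogeneous geodesic metric spaces. Up to scale, they are the Euclidean, spherical and hyperbolic spaces of finite or infinite dimension, the Urysohn space, and a one-parameter family which contains the Urysohn sphere. We then solve the oscillation stability problem for all of them: Such a space is oscillation stable exactly when it is bounded and its geodesics branch.
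\end{abstract}

\maketitle

\section{Introduction.}

This article deals with two questions about ultrahomogeneous metric spaces: which ones exist, and which ones are oscillation stable. We answer both for the spaces that are complete, separable and geodesic.

A metric space $X$ is \emph{ultrahomogeneous} if its group of surjective isometries contains an extension of each distance preserving map between finite subsets of $X$. A \emph{geodesic} is a distance preserving map from a compact interval into $X$, and $X$ is \emph{geodesic} if any two points are joined by one. Finally, $X$ is \emph{oscillation stable}, or \emph{approximately indivisible}, if for each coloring of $X$ with finitely many colors and each $\vep>0$, some isometric copy of $X$ lies within distance $\vep$ of a single color class. For complete separable ultrahomogeneous spaces, this is the notion of Kechris, Pestov and Todorcevic \cite{KPT}. The two best known bounded examples, the unit sphere $\mathbb{S}^\infty$ of $\ell_2$ and the Urysohn sphere $\s$, behave in opposite ways:

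\begin{thm*}[Odell-Schlumprecht \cite{OS}]
$\mathbb{S}^\infty$ is not oscillation stable.
\end{thm*}

\begin{thm*}[Nguyen Van Th\'e-Sauer \cite{NS}]
$\s$ is oscillation stable.
\end{thm*}

The second result rests on a discretization due to Lopez-Abad and Nguyen Van Th\'e \cite{LN}. These authors turned to $\s$ in the hope that a general theory of approximate indivisibility would throw light on $\mathbb{S}^\infty$, and the relation between the two problems is the last question of the memoir \cite{N}. Since then, Sauer \cite{Sa} has extended the positive result to bounded spaces of Urysohn type with other distance sets, and Bice, de Rancourt, Hubi\v{c}ka and Kone\v{c}n\'y \cite{BRHK} have found a short proof for $\s$. In all these works, the finite subspaces of the space are prescribed in advance. A general answer requires knowing what they can be.

For locally compact spaces, this is classical. Write $\mathbb{E}^n$, $\mathbb{S}^n$ and $\mathbb{H}^n$ for the Euclidean, spherical and hyperbolic spaces of dimension $n$, with their geodesic metrics. For $n=\infty$ we mean the separable Hilbertian models. After the work of Birkhoff \cite{Bi} and Busemann (see \cite{Bu}), the classification of two-point homogeneous spaces gave:

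\begin{thm*}[Wang \cite{W}, Tits \cite{T}]
Let $P$ be a complete locally compact geodesic space with at least two points. Assume that every isometry between subsets of $P$ of size at most three extends to an isometry of $P$ onto itself. Then, up to scale, $P$ is $\mathbb{E}^n$, $\mathbb{S}^n$ or $\mathbb{H}^n$ for some finite $n$.
\end{thm*}

Urysohn's universal space $\Ur$ \cite{U} shows that new spaces appear without local compactness. We refer to \cite{Bo} for a survey, and to Lebedeva and Petrunin \cite{LP} for a partial classification under the stronger requirement that isometries between arbitrary subsets extend. That requirement excludes $\Ur$, $\s$ and $\mathbb{S}^\infty$. To our knowledge, the following has remained open.

\medskip
\textbf{Question.} What are the complete separable ultrahomogeneous geodesic spaces? Which of them are oscillation stable?
\medskip

The answer involves one more family. Let $0<D<\infty$ and $2D\leqslant C\leqslant 3D$, or let $D=C=\infty$. Denote by $\K_{D,C}$ the class of finite metric spaces of diameter at most $D$ in which every triangle has perimeter at most $C$. Perimeter bounds of this kind are familiar from Cherlin's catalogue of metrically homogeneous graphs \cite{Ch}, and Urysohn's construction applies to them:

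\begin{prop}\label{prop:exist}
Up to isometry, there is exactly one complete separable ultrahomogeneous space $\Ur_{D,C}$ whose finite subspaces are the members of $\K_{D,C}$. It is geodesic, and it contains a copy of every separable metric space whose finite subspaces belong to $\K_{D,C}$.
\end{prop}

Thus $\Ur_{\infty,\infty}=\Ur$ and $\Ur_{1,3}=\s$. Say that \emph{geodesics branch} in $X$ if two distinct geodesics $[0,l]\to X$ agree on a neighborhood of $0$. This happens in each $\Ur_{D,C}$, since all small finite metric spaces embed there. Our main result is:

\begin{thm}\label{thm:class}
Let $X$ be a complete separable ultrahomogeneous geodesic space with at least two points.
\begin{enumerate}[(i)]
\item If geodesics do not branch, then up to scale $X$ is $\mathbb{E}^n$, $\mathbb{S}^n$ or $\mathbb{H}^n$ for some $1\leqslant n\leqslant\infty$.
\item If geodesics branch, then up to scale $X$ is $\Ur$, or $\Ur_{1,C}$ for a unique $C\in[2,3]$.
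\end{enumerate}
\end{thm}

No universality is assumed here. In the unbounded case, one pair of branching geodesics forces $X$ to contain every separable metric space. With the list in hand, we can settle the second half of the question:

\begin{thm}\label{thm:osc}
For $X$ as in Theorem \ref{thm:class}, the following are equivalent:
\begin{enumerate}[(i)]
\item $X$ is oscillation stable.
\item $X$ is bounded and its geodesics branch.
\item Up to scale, $X$ is $\Ur_{1,C}$ for some $C\in[2,3]$.
\end{enumerate}
\end{thm}

In particular, the Hilbert sphere is the only bounded non-compact space of this kind which is not oscillation stable. The theorem of Odell and Schlumprecht is used here, not reproved.

Section \ref{sec:branch} proves part (ii) of Theorem \ref{thm:class} and is the core of the paper. Section \ref{sec:nonbranch} proves part (i) by a reduction to the locally compact case. Theorem \ref{thm:osc} is proved in section \ref{sec:osc}. Some open problems follow, and an Appendix contains the proof of Proposition \ref{prop:exist}.

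\section{Branching geodesics.}\label{sec:branch}

In this section and the next, $X$ is as in Theorem \ref{thm:class} and $D\in(0,\infty]$ is its diameter. We write $|xy|$ for the distance, and
\[ I(x,y)=\{z:|xz|+|zy|=|xy|\},\qquad \Sigma(a,r)=\{x:|ax|=r\}. \]
For a finite $F\subset X$, let $G_F$ be the group of isometries of $X$ fixing each point of $F$, and let $\pi_F(x)=(|ax|)_{a\in F}$. By ultrahomogeneity, the fibers of $\pi_F$ are the orbits of $G_F$.

Let $C$ be the supremum of the perimeters of triangles in $X$, degenerate ones included. Then $2D\leqslant C\leqslant 3D$, and all finite subspaces of $X$ belong to $\K_{D,C}$. In view of Proposition \ref{prop:exist}, part (ii) of Theorem \ref{thm:class} amounts to:

\begin{prop}\label{prop:age}
If geodesics branch, then every member of $\K_{D,C}$ embeds in $X$.
\end{prop}

The idea is to move one point at a time while prescribing its distances to the others. Call a triple of numbers in $(0,D)$ \emph{regular} if it satisfies the three triangle inequalities strictly and its sum is less than $C$. For a nonempty finite $F\subset X$, set
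\[ U_F=\{v\in(0,D)^F : (v_a,v_b,|ab|)\text{ is regular for all }a\neq b\text{ in }F\}. \]
This is an open convex set. A point $x$ is \emph{regular over} $F$ if $\pi_F(x)\in U_F$.

\begin{prop}\label{prop:move}
Assume that geodesics branch. If $x$ is regular over $F$ and $v\in U_F$, there is $y\in X$ with $\pi_F(y)=v$ and $|xy|=\|v-\pi_F(x)\|_\infty$.
\end{prop}

Subsections \ref{ss:steps} to \ref{ss:many} prove this, and Proposition \ref{prop:age} is deduced in subsection \ref{ss:age}. Branching is assumed from subsection \ref{ss:bigons} to the end of the section.

\subsection{Steps and slices.}\label{ss:steps}

\begin{lemma}\label{lem:extend}
If $r$ is finite and $|ax|\leqslant r\leqslant D$, there is $y\in\Sigma(a,r)$ with $x\in I(a,y)$.
\end{lemma}

\begin{proof}
If $r<D$, take a geodesic of length $r$ and map its points of parameters $0$ and $|ax|$ to $a$ and $x$. If $r=D$, apply this repeatedly with radii increasing to $D$. The resulting points form a Cauchy sequence, and its limit is as required.
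\end{proof}

Let $F$ be finite and nonempty, and let $\sigma\in\{-1,1\}^F$. A pair $(x,y)$ is a \emph{$\sigma$-step over $F$}, of length $|xy|$, if
\[ \pi_F(y)=\pi_F(x)+|xy|\,\sigma. \]
In that case $(x,z)$ and $(z,y)$ are $\sigma$-steps for every $z\in I(x,y)$. Conversely, if $(x,z)$ and $(z,y)$ are $\sigma$-steps, then so is $(x,y)$, and the lengths add. The next lemma says that two steps can be spliced when their distances to another point cross.

\begin{lemma}\label{lem:cross}
Let $(x,y)$ and $(x',y')$ be $\sigma$-steps over $F$ of length $l$, with $\pi_F(x)=\pi_F(x')$. If $b\in X$ satisfies $(|bx|-|bx'|)(|by|-|by'|)\leqslant0$, there is a $\sigma$-step $(x,y'')$ of length $l$ with $|by''|=|by'|$.
\end{lemma}

\begin{proof}
Take geodesics $\gamma$ from $x$ to $y$ and $\gamma'$ from $x'$ to $y'$. Then $\pi_F\circ\gamma=\pi_F\circ\gamma'$, and $|b\gamma(t)|=|b\gamma'(t)|$ for some $t$. Choose $g\in G_{F\cup\{b\}}$ with $g\gamma'(t)=\gamma(t)$, and set $y''=gy'$.
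\end{proof}

When a center $a$ is fixed, we call $|ax|$ the \emph{level} of $x$. If $x\in I(a,y)$, we say that $x$ is a \emph{predecessor} of $y$, that $y$ is a \emph{successor} of $x$, and that the two points are \emph{comparable}. The comparable pairs are the steps over $\{a\}$. The \emph{slice} $L_a(x,r)$ is the set of points of level $r$ comparable with $x$. For finite $r\in[0,D]$ it is nonempty by Lemma \ref{lem:extend}, and it is one orbit of $G_{\{a,x\}}$. Its diameter depends only on $r'=|ax|$ and $r$, and is denoted by $w(r',r)$.

\begin{lemma}\label{lem:convex}
\begin{enumerate}[(a)]
\item If $y_1,y_2\in L_a(x,r)$, $y'\in\Sigma(a,r)$ and $|by_1|\leqslant|by'|\leqslant|by_2|$, then $|by|=|by'|$ for some $y\in L_a(x,r)$.
\item If $y,y'\in\Sigma(a,r)$ and $|yy'|<w(r',r)$, then some point of level $r'$ is comparable with both.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $x'\in L_a(y',|ax|)$. Apply Lemma \ref{lem:cross} to $(x,y_1)$ and $(x',y')$ if $|bx'|\leqslant|bx|$, and to $(x,y_2)$ and $(x',y')$ otherwise.

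(b) Choose $x\in L_a(y,r')$. Since $L_a(x,r)$ is an orbit containing $y$, it has a point at distance more than $|yy'|$ from $y$. By (a) with $b=y_1=y$, it has a point $y''$ with $|yy''|=|yy'|$. If $g\in G_{\{a,y\}}$ maps $y''$ to $y'$, then $gx$ is as required.
\end{proof}

\subsection{From branching to non-uniqueness of geodesics.}\label{ss:bigons}

In a real tree, geodesics branch but never meet again. Separability rules this out.

\begin{lemma}\label{lem:bigon}
\begin{enumerate}[(a)]
\item If $0<t<|pq|$, then $I(p,q)\cap\Sigma(p,t)$ has at least two points.
\item For each $\delta>0$ there is $\eta(\delta)>0$ with the following property. If $\delta\leqslant r\leqslant D-\delta$, then any two points of $\Sigma(a,r)$ at distance less than $\eta(\delta)$ have a common predecessor of level $r-\delta$ and a common successor of level $r+\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that for some $\lambda>0$, any two points at distance at most $\lambda$ are joined by only one geodesic. Look at two branching geodesics near the end of their common initial segment. We obtain $\mu\in(0,\lambda/2]$ and geodesics $\gamma_1,\gamma_2:[-\mu,\mu]\to X$ which agree on $[-\mu,0]$ and differ at each point of $(0,\mu]$. In particular $w(\mu/2,\mu)>0$.

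Fix a geodesic $\gamma$ of length $\mu/2$ issued from $a$. By homogeneity, for each $\tau\in(0,\mu/2)$ some geodesic of the same length agrees with $\gamma$ exactly on $[0,\tau]$. By uniqueness, these geodesics have distinct endpoints. So $\Sigma(a,\mu/2)$ is uncountable. On the other hand, each point of $\Sigma(a,\mu)$ has a unique predecessor of level $\mu/2$. The resulting map $\Sigma(a,\mu)\to\Sigma(a,\mu/2)$ is onto, and it is locally constant by Lemma \ref{lem:convex}(b). This contradicts separability.

Hence, given $\delta>0$, there are $p_0,q_0$ with $|p_0q_0|<\delta$ and distinct $c_1,c_2\in I(p_0,q_0)$ with $|p_0c_1|=|p_0c_2|$. Let $\gamma$ be any geodesic whose domain contains $[r-\delta,r+\delta]$. Map $p_0$ to $\gamma(r-|p_0c_1|)$ and $q_0$ to $\gamma(r+|c_1q_0|)$ by an isometry. The images of $c_1$ and $c_2$ are then midpoints of $\gamma(r-\delta)$ and $\gamma(r+\delta)$. This gives (a). It also gives $w(r\pm\delta,r)\geqslant|c_1c_2|$ whenever $\delta\leqslant r\leqslant D-\delta$, so (b) follows from Lemma \ref{lem:convex}(b).
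\end{proof}

\subsection{From non-uniqueness to connectedness of spheres.}

An \emph{$\vep$-chain} is a finite sequence whose consecutive terms are at distance at most $\vep$. A set is \emph{$\vep$-connected} if any two of its points are joined by an $\vep$-chain inside it.

\begin{lemma}\label{lem:chain}
Let $0<|ax|<r<D$. Then $L_a(x,r)$ and $\Sigma(a,r)$ are $\vep$-connected for every $\vep>0$.
\end{lemma}

\begin{proof}
Set $\delta=\min(|ax|,\vep/4)$, and fix $h\in(0,\vep/4]$ with $2h<\eta(\delta)$. We show that $L_a(u,r)$ is $\vep$-connected whenever $|ax|\leqslant|au|\leqslant r$, by downward induction on the level of $u$ in steps of size $h$. If $|au|\geqslant r-\vep/2$, this slice has diameter at most $\vep$. Otherwise, it is the union of the slices $L_a(z,r)$ for $z\in L_a(u,|au|+h)$, which are $\vep$-connected by induction. Two such points $z$ are at distance at most $2h$, so they have a common successor of level $|au|+h+\delta\leqslant r$. The corresponding slices therefore meet, and $L_a(u,r)$ is $\vep$-connected.

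So for $0<|au|<r$, the slice $L_a(u,r)$ lies in a single $\vep$-connected component $E(u)$ of $\Sigma(a,r)$. The map $E$ is locally constant. Indeed, let $u'$ be close to $u$ and take $u''\in L_a(u',|au|)$. Then $E(u'')=E(u')$, because one of the two slices contains the other. Also $|uu''|\leqslant2|uu'|$, so $E(u'')=E(u)$ by Lemma \ref{lem:bigon}(b).

Now let $y,y'\in\Sigma(a,r)$ have predecessors $z,z'$ of level $r/3$. By Lemma \ref{lem:bigon}(a), some geodesic from $z$ to $z'$ avoids $a$. Its points have level at most $2r/3$. Thus $E(z)=E(z')$, and this component contains $y$ and $y'$.
\end{proof}

For finite $r,l\in[0,D]$, let $J(r,l)$ be the set of those $s$ for which $X$ contains a triangle with sides $r,l,s$. If $|ab|=l$, then $J(r,l)=\{|by|:y\in\Sigma(a,r)\}$. Its least element is $|r-l|$.

\begin{lemma}\label{lem:interval}
Let $0<r<D$ and $|ab|=l$.
\begin{enumerate}[(a)]
\item $J(r,l)$ is an interval. So is $\{|by|:y\in L_a(x,r)\}$, for every $x$.
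\item Let $K\subset J(r,l)$ be a compact interval and $\vep>0$. There is $\kappa>0$ such that whenever $y\in\Sigma(a,r)$ and $|by|,s\in K$ differ by at most $\kappa$, some $y'\in\Sigma(a,r)$ satisfies $|by'|=s$ and $|yy'|<\vep$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $s$ lie between two elements of $J(r,l)$. Fix a summable sequence of positive numbers $\delta_k<\min(r,D-r)$. By Lemma \ref{lem:chain}, there are two points of $\Sigma(a,r)$ at distance less than $\eta(\delta_1)$ whose distances to $b$ are respectively $\leqslant s$ and $\geqslant s$. Let $x_1$ be a common predecessor of level $r-\delta_1$. Repeat the argument inside $L_a(x_1,r)$ with $\delta_2$ to obtain $x_2$, and so on. Then $|x_kx_{k+1}|\leqslant\delta_k+\delta_{k+1}$ and $\big||bx_k|-s\big|\leqslant\delta_k$. The limit $y$ of $(x_k)$ lies in $\Sigma(a,r)$ and satisfies $|by|=s$. The statement about slices follows by Lemma \ref{lem:convex}(a).

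(b) Take $0<\delta<\min(r,D-r,\vep/4)$. Join two points of $\Sigma(a,r)$, whose distances to $b$ are the endpoints of $K$, by a chain in $\Sigma(a,r)$ with gaps less than $\eta(\delta)$. Two consecutive points lie in a slice of diameter at most $2\delta$. By (a), $K$ is covered by finitely many compact intervals, each contained in the image of such a slice under $z\mapsto|bz|$. Let $\kappa$ be smaller than the distance between any two of these intervals that are disjoint. Then $|by|$ and $s$ lie in two intervals with a common point $s'$. Using $G_{\{a,b\}}$ to move the two slices, we go from $y$ to a point at distance $s'$ from $b$, and then to a point at distance $s$ from $b$. Each move stays in $\Sigma(a,r)$ and has length at most $2\delta$.
\end{proof}

\subsection{From connected spheres to triangles.}

\begin{lemma}\label{lem:triangle}
Every regular triple is the triple of sides of a triangle in $X$.
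\end{lemma}

\begin{proof}
Let $\psi(r,l)=\sup J(r,l)$. This function is symmetric. It is $1$-Lipschitz in each variable, since a vertex can be replaced by a comparable point of any level. Moreover $\psi(r,l)=r+l$ when $r+l\leqslant D$. By Lemma \ref{lem:interval}(a), it suffices to show that for $0<r,l<D$,
\[ \psi(r,l)=\min(r+l,\ D,\ C-r-l). \]
We may assume that $D<\infty$. The function $p(r,l)=r+l+\psi(r,l)$ is continuous and nondecreasing in each variable, so $p(D,D)=C$. We have to show that $p(r,l)=C$ when
\begin{equation}\label{eq:short}
s:=\psi(r,l)<\min(r+l,D).
\end{equation}
In that case $r+l>D$, and $\psi(D-l,l)=D$ gives $s\geqslant2D-r-l>|r-l|$.

For small $\vep>0$, the number $r$ does not belong to the interval $J(s+\vep,l)$, but it is at least the minimum $|s+\vep-l|$ of that interval. Hence $\psi(s+\vep,l)\leqslant r$, and in the limit $\psi(s,l)\leqslant r$. Now let $r<r'<D$. Each $s'\in J(r',l)$ satisfies
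\[ r'\leqslant\psi(s',l)\leqslant r+|s'-s|. \]
So the interval $J(r',l)$ has no point at distance less than $r'-r$ from $s$. Its minimum $|r'-l|$ is less than $s+r'-r$, and therefore $\psi(r',l)\leqslant s-(r'-r)$. It follows that $p(r',l)=p(r,l)$ and that \eqref{eq:short} holds at $(r',l)$. The same argument applies to the second variable. Letting both variables tend to $D$, we get $p(r,l)=C$.
\end{proof}

The next lemma shows that the non-uniqueness of geodesics is visible from any third point in regular position.

\begin{lemma}\label{lem:fat}
Let $K$ be a compact interval such that $(r,|ab|,s)$ is regular for all $s\in K$. For every small enough $\delta>0$ there is $\kappa>0$ such that, for all $y\in\Sigma(a,r)$ with $|by|\in K$, the set $\{|bz|:z\in L_a(y,r-\delta)\}$ contains an interval of length $\kappa$.
\end{lemma}

\begin{proof}
For small $\delta$ we have $2\delta\leqslant r$ and, by Lemma \ref{lem:triangle}, $K+[-2\delta,2\delta]\subset J(r-\delta,|ab|)$. By Lemma \ref{lem:interval}(b), there is $\kappa\in(0,\delta]$ such that for every $s\in K+[-\delta,\delta]$, there are $z^+,z^-\in\Sigma(a,r-\delta)$ with $|bz^\pm|=s\pm\kappa$ and $|z^+z^-|<\eta(\delta)$.

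Given $y$, choose $z\in L_a(y,r-\delta)$ and take $z^\pm$ for $s=|bz|$. These two points have a common successor $y'$ of level $r$. Apply Lemma \ref{lem:cross} to $(y,z)$ and $(y',z^-)$ if $|by'|\geqslant|by|$, and to $(y,z)$ and $(y',z^+)$ otherwise. It gives a point of $L_a(y,r-\delta)$ whose distance to $b$ is $|bz|-\kappa$ or $|bz|+\kappa$. Lemma \ref{lem:interval}(a) supplies the intermediate values.
\end{proof}

\subsection{From triangles to steps over two points.}

We first reduce Proposition \ref{prop:move} to the existence of short steps. Say that $\sigma\in\{-1,1\}^F$ is \emph{available} if every point regular over $F$ is the origin of a $\sigma$-step of positive length.

\begin{lemma}\label{lem:continue}
If $\sigma$ is available, $x$ is regular over $F$, $t>0$ and $\pi_F(x)+t\sigma\in U_F$, then there is a $\sigma$-step of length $t$ from $x$. If every $\sigma$ is available, then Proposition \ref{prop:move} holds for $F$.
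\end{lemma}

\begin{proof}
Let $T$ be the set of lengths at most $t$ of $\sigma$-steps from $x$. The endpoints of the steps of a given length form one orbit of $G_{F\cup\{x\}}$, so every step from $x$ can be prolonged to any greater length in $T$. By completeness, $T$ has a maximum. The corresponding endpoint is regular by convexity of $U_F$, so availability forces $\max T=t$.

For the second statement, write $v-\pi_F(x)=\sum_jt_j\sigma^j$, where the $\sigma^j$ are sign vectors, $t_j\geqslant0$ and $\sum_jt_j=\|v-\pi_F(x)\|_\infty$. Perform in turn a $\sigma^j$-step of length $t_j/N$ for each $j$, and repeat this $N$ times. For large $N$, the polygonal path followed by $\pi_F$ stays in $U_F$, so all the steps exist. The final point $y$ has $\pi_F(y)=v$ and $|xy|\leqslant\sum_jt_j$. Equality holds since $\pi_F$ is $1$-Lipschitz.
\end{proof}

For $|F|=1$, Proposition \ref{prop:move} follows from Lemma \ref{lem:extend}. The decisive case is the next one.

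\begin{lemma}\label{lem:two}
Proposition \ref{prop:move} holds for $F=\{a,b\}$.
\end{lemma}

\begin{proof}
We first show that $\sigma$ is available when $\sigma_a=-1$. Let $x$ be regular over $F$. Take $t>0$ so small that the closed $\|\cdot\|_\infty$-ball of radius $2t$ about $\pi_F(x)$ lies in $U_F$, and that $c\mapsto|bc|$ is not constant on
\[ Z=\{c\in I(x,a):|xc|=t\}. \]
The latter is possible by Lemma \ref{lem:fat}. Then
\[ m=\sup_{c\in Z}\sigma_b\,(|bc|-|bx|) \]
belongs to $(-t,t]$.

\begin{claim}
$m=t$.
\end{claim}

Assuming the claim, Lemma \ref{lem:interval}(b), with center $x$ and $K=[|bx|-t,|bx|+t]$, gives $c\in Z$ and $c'\in\Sigma(x,t)$ such that $|bc'|=|bx|+\sigma_bt$ and $|cc'|<\eta(t/2)$. By Lemma \ref{lem:bigon}(b), there is $y\in I(x,c)\cap I(x,c')$ with $|xy|=t/2$. Then $(x,y)$ is a $\sigma$-step.

To prove the claim, suppose that $m<t$. Take a compact neighborhood $K$ of $|bx|+\sigma_bm$ which is an interval inside $(|bx|-t,|bx|+t)$. For $s\in K$, both $(t,|xb|,s)$ and $(|xa|-t,|ab|,s)$ are regular. Apply Lemma \ref{lem:fat} with center $x$ and with center $a$. We get $\delta>0$ and $\kappa\in(0,t)$ such that, for every $c\in Z$ with $|bc|\in K$, the distances from $b$ to each of the two sets
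\[ A_c=I(x,c)\cap\Sigma(c,\delta),\qquad A'_c=I(a,c)\cap\Sigma(c,\delta) \]
cover a closed interval of length $\kappa$. Fix such a point $c$ with $\sigma_b(|bc|-|bx|)>m-\kappa/2$. Choose $x'\in A_c$ and $a'\in A'_c$ so that $|bx'|$ and $|ba'|$ are the midpoints of the two intervals. By Lemma \ref{lem:extend}, or by moving from $b$ towards $c$, find $b'$ with
\[ |bb'|=\kappa/2,\qquad|b'c|=|bc|+\sigma_b\kappa/2. \]
By the choice of $x'$ and $a'$, there are $x''\in A_c$ and $a''\in A'_c$ with $|bx''|=|b'x'|$ and $|ba''|=|b'a'|$. Since $c\in I(x,a)$, we also have $|x''a''|=2\delta=|x'a'|$. So an isometry $g$ maps $(x',a',b')$ to $(x'',a'',b)$. The point $gc$ is at distance $\delta$ from $x''$ and from $a''$, hence belongs to $Z$. But its distance to $b$ is $|b'c|$, and $\sigma_b(|b'c|-|bx|)>m$. This contradiction proves the claim.

Exchanging $a$ and $b$, we see that every $\sigma\neq(1,1)$ is available. Finally, let $x$ be regular and $t>0$ small. By Lemma \ref{lem:triangle}, some $y_0$ has $\pi_F(y_0)=\pi_F(x)+(t,t)$. By Lemma \ref{lem:continue}, there is a $(-1,-1)$-step $(y_0,x_0)$ of length $t$. An element of $G_F$ taking $x_0$ to $x$ turns $(x_0,y_0)$ into a $(1,1)$-step from $x$. We conclude by Lemma \ref{lem:continue}.
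\end{proof}

\subsection{From two points to finite sets.}\label{ss:many}

We finish the proof of Proposition \ref{prop:move} by induction on $|F|$. Let $F=F_0\cup\{b\}$ with $b\notin F_0$ and $n=|F_0|\geqslant2$. Let $x$ be regular over $F$, let $\sigma\in\{-1,1\}^F$, and let $\sigma^0$ be its restriction to $F_0$. By Lemma \ref{lem:continue}, we only need a $\sigma$-step of positive length from $x$. Fix $t>0$ such that the closed ball of radius $4t$ about $\pi_F(x)$ lies in $U_F$. All the moves below take place within distance $4t$ of $x$.

\begin{claim}
There is a $\sigma^0$-step $(x,c)$ over $F_0$, of length $t$, with $|bc|\neq|bx|-\sigma_bt$.
\end{claim}

This suffices. If $|bc|=|bx|+\sigma_bt$, then $(x,c)$ is a $\sigma$-step. Otherwise $x$ is regular over $\{c,b\}$, and Lemma \ref{lem:two} gives $y\neq x$ in $I(x,c)$ with $|by|=|bx|+\sigma_b|xy|$. Then $(x,y)$ is a $\sigma$-step.

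To prove the claim, use the induction hypothesis to get $\sigma^0$-steps $(x,c)$ and $(x,e)$ of lengths $t$ and $2t$. We may assume that $|bc|=|bx|-\sigma_bt$. The set $M=L_x(e,t)$ of midpoints of $x$ and $e$ has diameter $w\in(0,2t]$ by Lemma \ref{lem:bigon}(a). By Lemma \ref{lem:interval}(a), every number in $[0,w)$ is a distance between two points of $M$. Fix $\vep>0$ with $2n\vep<w$.

Starting from $c$, make $n$ moves of length $\vep$, one for each $a\in F_0$. The move associated with $a$, given by Lemma \ref{lem:two}, leaves the distance to $a$ unchanged and adds $\sigma_b\vep$ to the distance to $b$. In total, the distance to $b$ changes by $\sigma_bn\vep$, while each coordinate of $\pi_{F_0}$ changes by at most $(n-1)\vep$. By the induction hypothesis, one more move of length at most $(n-1)\vep$ restores $\pi_{F_0}$. We reach a point $c'$ such that
\[ \pi_{F_0}(c')=\pi_{F_0}(c),\qquad|cc'|<w,\qquad\sigma_b|bc'|>\sigma_b|bc|. \]

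Choose $c_1,c_2\in M$ with $|c_1c_2|=|cc'|$. Both have the same image as $c$ under $\pi_{F_0}$, so some $g\in G_{F_0}$ maps $(c_1,c_2)$ to $(c,c')$. Set $x'=gx$. Then $(x',c')$ is a $\sigma^0$-step of length $t$. Also $|x'c|=t$, which gives
\[ \sigma_b|bx'|\leqslant\sigma_b|bc|+t=\sigma_b|bx|. \]
Lemma \ref{lem:cross} thus applies to $(x,c)$ and $(x',c')$. It gives a $\sigma^0$-step $(x,c'')$ of length $t$ with $|bc''|=|bc'|\neq|bc|$, as required. \qed

\subsection{Proof of Proposition \ref{prop:age}.}\label{ss:age}

Call a metric on $\{1,\dots,n\}$ \emph{regular} if its nonzero values lie in $(0,D)$ and all its triangles are regular. These metrics form a nonempty open convex subset of $\R^{\binom n2}$.

Suppose that $(x_1,\dots,x_n)$ realizes a regular metric $\rho$, and let $\rho'$ be another one. Join $\rho$ to $\rho'$ by a polygonal path of regular metrics, of $\ell_1$-length $\|\rho-\rho'\|_1$, whose segments are parallel to the coordinate axes. By Proposition \ref{prop:move}, each segment can be followed by moving one point a distance equal to the length of the segment. So $\rho'$ is realized by a tuple $(x'_1,\dots,x'_n)$ with
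\begin{equation}\label{eq:lip}
\max_i|x_ix'_i|\leqslant\|\rho-\rho'\|_1.
\end{equation}

Next, some regular metric is realized for every $n$. This is clear for $n\leqslant2$. Suppose that $F\cup\{x\}$ realizes one, where $F\neq\emptyset$ and $x\notin F$. For small $\vep$, Proposition \ref{prop:move} gives $p,q\in\Sigma(x,\vep)$ with $\pi_F(p)=\pi_F(x)-\vep\mathbf 1$ and $\pi_F(q)=\pi_F(x)+\vep\mathbf 1$. Then $x$ is a midpoint of $p$ and $q$. By Lemma \ref{lem:bigon}(a) there is another midpoint $z$, and $\pi_F(z)=\pi_F(x)$. If $\vep$ is small enough, $F\cup\{x,z\}$ realizes a regular metric.

Finally, let $\rho$ be any metric in $\K_{D,C}$, and let $\rho_0$ be a regular metric on the same set. The metrics $(1-2^{-k})\rho+2^{-k}\rho_0$ are regular. By \eqref{eq:lip}, they are realized by a Cauchy sequence of tuples, whose limit realizes $\rho$. \qed

\section{Non-branching geodesics.}\label{sec:nonbranch}

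We now assume that geodesics do not branch, and prove part (i) of Theorem \ref{thm:class}. The method is to construct locally compact planes, using reflections in the manner of Busemann \cite{Bu}, and to apply the theorem of Wang and Tits to them.

By Lemma \ref{lem:extend}, a nontrivial geodesic can be continued in both directions, and the continuation is unique. It therefore extends to a unique \emph{line}, that is, a map $\ell:\R\to X$ which preserves distances on every interval of length at most $D$. Two points at distance less than $D$ are joined by only one geodesic. Indeed, two such geodesics could be given a common continuation beyond one endpoint, and would branch when read backwards. So two points at distance in $(0,D)$ lie on a unique line, and the restriction of an isometry to that line is determined by the images of the two points.

If $D<\infty$, then every line has period $2D$. To see this, take $\vep>0$ small and write $|\ell(0)\ell(D+\vep)|=D-\vep'$, where $0\leqslant\vep'\leqslant\vep$. Some isometry fixes $\ell(0)$ and exchanges $\ell(D-\vep')$ with $\ell(D+\vep)$. It maps $\ell(t)$ to $\ell(2D+\vep-\vep'-t)$, so $\ell(0)=\ell(2D+\vep-\vep')$. Letting $\vep\to0$ gives $\ell(0)=\ell(2D)$, and the same holds for all translates of $\ell$. In particular, if $X$ consists of one line, it is $\mathbb{E}^1$ or $\mathbb{S}^1$ up to scale. We exclude this case from now on.

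For a finite $F\subset X$, let $\cl(F)$ be the set of fixed points of $G_F$. It is closed, and it contains the line through any two of its points at distance in $(0,D)$. A \emph{plane} is a set $\cl(a,b,c)$, where $a,b,c$ are not on a common line.

\begin{prop}\label{prop:plane}
Any two planes are isometric, and each plane satisfies the hypotheses of the theorem of Wang and Tits.
\end{prop}

Fix $r$ with $0<4r<D$. Given a base point $o$, set $\Sigma=\Sigma(o,r)$. For $u\in\Sigma$, let $\ell_u$ be the line with $\ell_u(0)=o$ and $\ell_u(r)=u$, and set $-u=\ell_u(-r)$. We call $u$ the \emph{direction} of the points $\ell_u(t)$, $0<t<D$.

\subsection{From planes to constant curvature.}

Assume Proposition \ref{prop:plane}. After rescaling, there is $k\in\{0,1,-1\}$ such that all planes are model spaces of curvature $k$. According to the value of $k$, let $\sn t$ stand for $t$, $\sin t$ or $\sinh t$, and let $B(x,y)$ stand for
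\[ \tfrac12(|ox|^2+|oy|^2-|xy|^2),\quad\cos|xy|-\cos|ox|\cos|oy|,\quad\cosh|ox|\cosh|oy|-\cosh|xy|. \]
A line and a point always lie in a plane. Hence $f(t)=B(\ell(t),y)$ satisfies $f''+kf=0$ for every line $\ell$ and every $y\in X$. Write $B_x=B(x,\cdot)$. Since $B_o=0$, we get
\begin{equation}\label{eq:radial}
B_{\ell_u(t)}=\frac{\sn t}{\sn r}\,B_u\qquad(u\in\Sigma,\ t\in\R).
\end{equation}
Likewise, if $\gamma$ is the geodesic of length $l>0$ from $u\in\Sigma$ to $v\in\Sigma$, then
\[ (\sn l)\,B_{\gamma(t)}=\sn(l-t)\,B_u+(\sn t)\,B_v. \]
So every positive combination of $B_u$ and $B_v$ is a multiple of some $B_{\gamma(t)}$. Together with \eqref{eq:radial}, this shows that $V=\{\lambda B_u:\lambda\geqslant0,\ u\in\Sigma\}$ is a vector space.

As $B$ is symmetric, $\langle B_x,B_y\rangle=B(x,y)$ defines a bilinear form on $V$. It is positive definite because $B(u,u)=\sn^2r$ for $u\in\Sigma$. On $\Sigma$, the value $B(u,v)$ is a continuous strictly decreasing function of $|uv|\in[0,2r]$. Therefore $u\mapsto\hat u=B_u/\sn r$ is a uniform homeomorphism from $\Sigma$ onto the unit sphere of $V$, and $V$ is a separable Hilbert space. Finally, \eqref{eq:radial} gives
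\[ B(\ell_u(s),\ell_v(t))=\sn s\,\sn t\,\langle\hat u,\hat v\rangle. \]
This is the law of cosines in polar coordinates. So $X$ is isometric to the model space of curvature $k$ with tangent space $V$. \qed

\subsection{Proof of Proposition \ref{prop:plane}.}

We use Effros' theorem \cite{E}: If a Polish group acts continuously and transitively on a Polish space, then the orbit maps are open. The Polish group $G_{\{o\}}$ acts transitively on each sphere about $o$. So for $0<t<D$, the equivariant bijection $u\mapsto\ell_u(t)$ from $\Sigma$ to $\Sigma(o,t)$ is a homeomorphism. Since lines are $1$-Lipschitz, it follows that $\ell_u(t)$ is jointly continuous in $u$ and $t\in[0,D]$, and that the direction of $x$ depends continuously on $x$ when $0<|ox|<D$.

Let $u,w\in\Sigma$ with $w\neq\pm u$, and set $\Gamma(u,w)=\Sigma\cap\cl(o,u,w)$. The four geodesics from $\pm u$ to $\pm w$ avoid $o$. Let $K(u,w)$ be the set of directions of their points. It is a compact subset of $\Gamma(u,w)$ and contains a path from $u$ to $-u$. In particular, it has points at every distance in $[0,2r]$ from $u$. We also have
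\begin{equation}\label{eq:exchange}
\Gamma(u,z)=\Gamma(u,w)\qquad\text{for all }z\in K(u,w)\smallsetminus\{\pm u\}.
\end{equation}
Indeed, $z$ is the direction of a point $p\neq\pm u$ on one of the four geodesics. An isometry fixing $o,u,z$ fixes $p$, hence that geodesic, hence $w$.

\begin{lemma}\label{lem:circle}
$\Gamma(u,w)$ is compact, and \eqref{eq:exchange} holds for all $z\in\Gamma(u,w)\smallsetminus\{\pm u\}$.
\end{lemma}

\begin{proof}
Write $v\perp u$ if $v\in\Sigma$ is equidistant from $u$ and $-u$. This relation is symmetric, because an isometry which fixes $o$ and exchanges $u,v$ also exchanges $-u,-v$. If $v_1,v_2\perp u$, then some isometry fixes $o,v_1,v_2$ and maps $u$ to $-u$. So every point of $\Gamma(v_1,v_2)$ is perpendicular to $u$.

By the intermediate value theorem, there is $v\in K(u,w)$ with $v\perp u$. By \eqref{eq:exchange}, $\Gamma:=\Gamma(u,w)$ equals $\Gamma(u,v)$. The only points of $\Gamma$ perpendicular to $u$ are $\pm v$. Otherwise, let $v'$ be another one. Then $K(v,v')\subset\Gamma$ contains a point $v''$ perpendicular to both $v$ and $u$. Some isometry fixes $o,u,v$ and maps $v''$ to $-v''$, contradicting $v''\in\Gamma$.

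Let $z\in\Gamma\smallsetminus\{\pm u\}$. The set $K(u,z)\subset\Gamma$ has a point perpendicular to $u$, which must be $\pm v$. So $\Gamma(u,z)=\Gamma$ by \eqref{eq:exchange}. Now take $z'\in K(u,v)$ with $|uz'|=|uz|$, and $g\in G_{\{o,u\}}$ with $gz'=z$. Then $g\Gamma=g\Gamma(u,z')=\Gamma(u,z)=\Gamma$. Hence $gv=\pm v$, so $g$ preserves $K(u,v)$ and $z\in K(u,v)$. Thus $\Gamma=K(u,v)$.
\end{proof}

\begin{lemma}\label{lem:antipode}
If $D<\infty$, then $\Sigma(o,D)$ is a single point.
\end{lemma}

\begin{proof}
Fix $u,w$ as above and $0<t<D$. For $z\in\Sigma$, each of the numbers $|uz|$ and $|\ell_u(t)\ell_z(t)|$ determines the $G_{\{o,u\}}$-orbit of $z$. So the second is an injective function $h:[0,2r]\to[0,D]$ of the first. It is continuous, since its composition with the continuous surjection $z\mapsto|uz|$ from the compact set $K(u,w)$ is continuous. As $h(0)=0$, it is increasing. The diameter of $\Sigma(o,t)$ is therefore $h(2r)=|\ell_u(t)\ell_u(-t)|$, which is at most $2(D-t)$ by periodicity. Let $t\to D$.
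\end{proof}

Thus, when $D<\infty$, each point has a unique antipode, which lies on every line through it. Three non-collinear points consequently have mutual distances in $(0,D)$. Let $P=\cl(o,b,c)$ be a plane, and let $u,w$ be the directions of $b,c$. Then $P$ is the union of the lines $\ell_z$ for $z\in\Gamma(u,w)$. By Lemma \ref{lem:circle}, its closed balls are compact. It is geodesic, since it contains the line through any two of its points at distance in $(0,D)$, and such a line passes through their antipodes.

Next, $P$ is generated by any three of its non-collinear points. For triples containing $o$, this follows from at most two applications of Lemma \ref{lem:circle}. In general, let $a'$ be a point of the triple. The three lines determined by $o,b,c$ have no common point, so by symmetry we may assume that $a'$ is not on the line $ob$. Then $P=\cl(o,b,a')$, and we apply the previous case with base point $a'$. It follows that an isometry of $X$ which maps three non-collinear points of $P$ into a plane $P'$ maps $P$ onto $P'$.

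Finally, let $a,b\in P$ and $a',b'\in P'$ with $|ab|=|a'b'|\in(0,D)$. Choose $c\in P$ off the line $ab$. At the base point $a'$, the plane $P'$ contains directions at every distance in $[0,2r]$ from the direction of $b'$. So it contains a point $c'$ such that $(a',b',c')$ is isometric to $(a,b,c)$. Hence some isometry maps $(a,b)$ to $(a',b')$ and $P$ onto $P'$. This shows that planes are isometric. With $P'=P$, it also shows that isometries between collinear subsets of $P$ of size at most three extend to $P$. Non-collinear triples were treated in the previous paragraph. \qed

\section{Oscillation stability.}\label{sec:osc}

We turn to Theorem \ref{thm:osc}. Its items (ii) and (iii) are equivalent by Theorem \ref{thm:class}. If $X$ is unbounded, fix $o\in X$ and color $x$ by the parity of $\lfloor|ox|\rfloor$. A copy of $X$ is connected and unbounded, so it passes through the middle of annuli of both colors, and $X$ is not oscillation stable. For finite $n$, the sphere $\mathbb{S}^n$ contains no proper copy of itself, so a partition into hemispheres shows that it is not oscillation stable. Neither is $\mathbb{S}^\infty$, by \cite{OS}: Its geodesic and Hilbertian metrics give the same copies and the same uniform structure. So (i) implies (iii). For the converse, a single space has to be considered.

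\begin{prop}\label{prop:anti}
$\Ur_{2,4}$ is oscillation stable.
\end{prop}

Indeed, let $2\leqslant C\leqslant3$. Rescaling shows that $\Ur_{C/2,C}$ is oscillation stable, and so is the space $Y$ obtained by truncating its metric at $1$. By Proposition \ref{prop:exist}, $Y$ embeds in $\Ur_{1,C}$. Conversely, $\Ur_{1,C}$ embeds in $\Ur_{C/2,C}$, and therefore in $Y$. Oscillation stability passes between two spaces that embed in each other, so $\Ur_{1,C}$ is oscillation stable.

The proof of Proposition \ref{prop:anti} is a signed version of the argument given for $\s$ in \cite{BRHK}, from which we take the idea of a distance between sequences that is compatible with rigid surjections. A surjection from $\omega$ onto a finite linear order, or onto $\omega$, is \emph{rigid} if its values make their first appearances in increasing order.

\begin{thm*}[Carlson-Simpson \cite{CS}]
Let $L$ be a finite linear order. For every Borel coloring of the rigid surjections $\omega\to L$ with finitely many colors, there is a rigid surjection $p:\omega\to\omega$ such that the maps $\xi\circ p$, for $\xi:\omega\to L$ a rigid surjection, all have the same color.
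\end{thm*}

Let $W$ be the unit sphere of $\ell_\infty$. Write $\|\xi\|_n=\max_{k\leqslant n}|\xi_k|$, and for $\xi,\zeta\in W$ set
\[ d(\xi,\zeta)=\inf_n\max\big(\|\xi-\zeta\|_n,\ 2-\|\xi+\zeta\|_n\big). \]

\begin{lemma}\label{lem:W}
$d$ is a separable pseudometric with $d(\xi,\zeta)\leqslant\|\xi-\zeta\|_\infty\leqslant2$. All its triangles have perimeter at most $4$.
\end{lemma}

\begin{proof}
The bound by the norm follows from $2-\|\xi+\zeta\|_n\leqslant2-2\|\xi\|_n+\|\xi-\zeta\|_n$. If $\xi$ and $\zeta$ agree up to $n$, then $d(\xi,\zeta)\leqslant2-2\|\xi\|_n$. These two facts give separability. Suppose that $d(\xi,\zeta)<s$ is witnessed at $n$ and $d(\zeta,\theta)<t$ at $n'\geqslant n$. Then $\|\zeta-\theta\|_n<t$, so $n$ witnesses $d(\xi,\theta)<s+t$. By symmetry, this proves the triangle inequality.

We next show that
\begin{equation}\label{eq:anti}
d(\xi,\zeta)+d(\xi,-\zeta)\leqslant2.
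\end{equation}
Set $\alpha_n=\|\xi-\zeta\|_n$ and $\beta_n=\|\xi+\zeta\|_n$, so that $\lim(\alpha_n+\beta_n)\geqslant2$. If $\alpha_n+\beta_n\leqslant2$ for all $n$, the left side of \eqref{eq:anti} is $4-\lim(\alpha_n+\beta_n)$. Otherwise, let $n$ be least with $\alpha_n+\beta_n>2$. Since $|\xi_n-\zeta_n|+|\xi_n+\zeta_n|\leqslant2$, we have $n\geqslant1$, and $\alpha_n=\alpha_{n-1}$ or $\beta_n=\beta_{n-1}$. Replacing $\zeta$ by $-\zeta$ if necessary, assume the former. Then $d(\xi,\zeta)\leqslant\alpha_n$ and $d(\xi,-\zeta)\leqslant2-\alpha_{n-1}$, which gives \eqref{eq:anti}. Finally,
\[ d(\xi,\theta)\leqslant d(\xi,-\zeta)+d(\theta,-\zeta)\leqslant4-d(\xi,\zeta)-d(\theta,\zeta).\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:anti}]
By Lemma \ref{lem:W} and Proposition \ref{prop:exist}, there is a distance preserving map $(W,d)\to\Ur_{2,4}$. A finite coloring of $\Ur_{2,4}$ thus induces a coloring of $W$ in which points at distance $0$ have the same color. Fix $m\geqslant1$. We find a copy of $\Ur_{2,4}$ in $(W,d)$ within distance $1/m$ of one color class.

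Order the set $L=\{j/m:|j|\leqslant m\}$ as
\[ 0,\ \tfrac1m,\ -\tfrac1m,\ \tfrac2m,\ -\tfrac2m,\ \dots,\ 1,\ -1. \]
Rigid surjections onto $L$ belong to $W$. Two of them which agree up to the first occurrence of the value $1$ are at distance $0$. The induced coloring is therefore Borel. Let $p$ be given by the theorem of Carlson and Simpson.

Let $(a_n)$ be dense in $\Ur_{2,4}$ and set $\psi_n(x)=1-|xa_n|$. Define a sequence $\Phi(x)\in W$ as follows. It begins with $0$. It then lists, for $n=0,1,\dots$ and within each $n$ for $i=1,\dots,m$, the three terms $\lambda,-\lambda,\lambda$, where $\lambda=\frac im\psi_n(x)$. The triangle inequality and the perimeter bound give
\[ |\psi_n(x)-\psi_n(y)|\leqslant|xy|\leqslant2-|\psi_n(x)+\psi_n(y)|, \]
and the right side tends to $|xy|$ when $a_n$ approaches $x$. Since $p$ is onto, it follows that
\[ d(\Phi(x)\circ p,\Phi(y)\circ p)=|xy|. \]

It remains to approximate $\Phi(x)$ uniformly within $1/m$ by a rigid surjection $\xi:\omega\to L$, for then $d(\Phi(x)\circ p,\xi\circ p)\leqslant1/m$. For a triple $\lambda,-\lambda,\lambda$, let $j=\lceil m|\lambda|\rceil$. Replace the triple by $\frac1m(j,-j,j)$ if $\lambda\geqslant0$, and by $\frac1m(1-j,j,-j)$ if $\lambda<0$. The running maximum of $j$ increases by at most one at a time, and it reaches $m$. So the values of the new sequence first appear in the prescribed order.
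\end{proof}

\section{Concluding remarks and open problems.}

Separability cannot be dropped from Theorem \ref{thm:class}, as the universal real trees of \cite{DP} show. In the proof of Proposition \ref{prop:age}, it is used only in Lemma \ref{lem:bigon}. Exact geodesics, on the other hand, are used throughout, which suggests the following.

\medskip
\textbf{Question.} Is every complete separable ultrahomogeneous length space geodesic?
\medskip

Connected examples that are not geodesic arise by composing a metric with a strictly increasing concave function, such as $t\mapsto\sqrt t$. This changes neither the isometric copies nor the uniform structure.

\medskip
\textbf{Question.} Let $X$ be a complete separable ultrahomogeneous space with at least two points, which is connected and oscillation stable. Is $X$ uniformly homeomorphic to some $\Ur_{1,C}$?
\medskip

Finally, Theorem \ref{thm:osc} identifies the absence of branching as the metric feature that singles out the Hilbert sphere. It would be interesting to derive the failure of oscillation stability directly from that feature. This would give the intrinsic proof of the theorem of Odell and Schlumprecht that was hoped for in \cite{LN}.

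\section{Appendix - Proof of Proposition \ref{prop:exist}.}

This is the usual construction of $\Ur$, with the perimeter bound checked along the way. Let $A\in\K_{D,C}$ be nonempty. A real function $f$ on $A$ is \emph{admissible} if $0\leqslant f\leqslant D$ and, for all $a,b\in A$,
\[ |f(a)-f(b)|\leqslant|ab|\leqslant\min\big(f(a)+f(b),\ C-f(a)-f(b)\big). \]
These functions describe the extensions of $A$ by at most one point within $\K_{D,C}$. Suppose that $A\cup\{y\}\in\K_{D,C}$, and set $g(a)=|ya|$. For $a,b\in A$,
\begin{align*}
f(a)-g(a)&\leqslant f(b)+|ab|-g(a)\leqslant f(b)+g(b),\\
f(a)-g(a)&\leqslant C-f(b)-|ab|-g(a)\leqslant C-f(b)-g(b),
\end{align*}
and the same holds with $f$ and $g$ exchanged. Hence $f$ remains admissible when extended by
\begin{equation}\label{eq:amalg}
f(y)=\max_{a\in A}|f(a)-g(a)|.
\end{equation}

Adding one point at a time, we can thus build a countable space $Y_0$, with all finite subspaces in $\K_{D,C}$, which realizes a dense set of admissible functions on each of its finite subsets. Let $Y$ be its completion. An admissible $f$ on a finite $A\subset Y$ is realized in $Y$ with arbitrarily small error: Extend it by \eqref{eq:amalg} to a nearby finite subset of $Y_0$, and realize it approximately there. If $y$ realizes $f$ with error at most $\vep$, extend $f$ to $y$ by \eqref{eq:amalg} and realize the extension with error at most $\vep/2$. The new point is within $2\vep$ of $y$. Iterating gives a Cauchy sequence whose limit realizes $f$ exactly.

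So $Y$ realizes all admissible functions on its finite subsets. Every ultrahomogeneous space whose finite subspaces are the members of $\K_{D,C}$ has the same property. For complete separable spaces, back and forth arguments on countable dense sets show that this property implies ultrahomogeneity, uniqueness and universality. Finally, $Y$ is complete and has midpoints, so it is geodesic. \qed

\end{document}
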